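\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}
\title{Lens and scattering rigidity of surfaces with trapped geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lens rigidity, scattering rigidity, trapped geodesics}

\begin{abstract}
We show that a compact orientable surface with nonpositive curvature and convex boundary is lens rigid, whatever its topology. We also show that two surfaces of Anosov type with the same scattering data are isometric, and that the flat cylinder is scattering rigid. The main step is that, on an orientable surface with convex boundary and no conjugate points, the lens data determine the homotopy classes of the geodesics.
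\end{abstract}

\maketitle

\section{Introduction}

This paper is about recovering a Riemannian surface from the way its geodesics enter and leave it, when some geodesics never leave. Unless we say otherwise, surfaces are smooth, compact and connected, with nonempty boundary. Our conventions are those of Croke and Herreros \cite{CH}.

Let $U^+\partial M$ consist of the unit vectors at $\partial M$ that point inward or are tangent to $\partial M$. For $v\in U^+\partial M$, the travel time $TT(v)\in[0,\infty]$ is the first positive time at which the geodesic $\gamma_v$ is back on the boundary. It is $0$ if $\gamma_v$ leaves $M$ at once or touches $\partial M$ at arbitrarily small positive times. Where $TT(v)<\infty$, the scattering map is $S(v)=\gamma_v'(TT(v))$.

An isometry $\partial M\to\partial M_1$ identifies the unit vectors along the two boundaries. The surfaces have the same \emph{scattering data} if the maps $S$ then agree, and the same \emph{lens data} if the travel times agree too. We call $M$ scattering rigid (resp.\ lens rigid) if, whenever $M_1$ has the same scattering (resp.\ lens) data, the boundary isometry extends to an isometry $M\to M_1$. Nothing is assumed about the topology, curvature or trapped geodesics of $M_1$.

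The boundary is \emph{convex} if its geodesic curvature satisfies $\kappa\geq0$. A surface is of \emph{Anosov type} if $\kappa>0$, there are no conjugate points, and the vectors trapped in both time directions form a hyperbolic set. Negatively curved surfaces with $\kappa>0$ are examples. We prove three rigidity theorems.

\begin{thm}\label{nonpos}
An orientable surface with nonpositive curvature and convex boundary is lens rigid.
\end{thm}

\begin{thm}\label{anosov}
If two surfaces of Anosov type have the same scattering data, then the isometry of their boundaries extends to an isometry of the surfaces.
\end{thm}

\begin{thm}\label{flat}
Every flat cylinder $[0,H]\times\R/L\Z$ is scattering rigid.
\end{thm}

Croke and Herreros proved Theorem \ref{nonpos} for flat cylinders and for negatively curved cylinders. For discs see \cite{Cr,Ot2,PU}, and for non-trapping surfaces without conjugate points see \cite{GMT}. Theorem \ref{flat} answers a question left open in \cite{CH} and again in \cite{CW}.

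Guillarmou \cite{Gu} showed that, among oriented surfaces of Anosov type, the scattering data determine the conformal class. Ceki\'c, Guillarmou and Lefeuvre conjectured lens rigidity within the Anosov class \cite[Conjecture 1.7]{CGL}, and proved it for nearby metrics on surfaces. The real analytic case is in \cite{BGJ}. Theorem \ref{anosov} proves the conjecture in dimension two, and does not use the travel times.

For smooth metrics on surfaces of general topology, the earlier global isometry theorems need \emph{marked} data. That is, one is told in advance that corresponding geodesics are homotopic. The marked problem was solved by Guillarmou and Mazzucchelli \cite{GM} in negative curvature, and by Erchenko and Lefeuvre \cite{EL} for Anosov type. Our main step removes the marking, and it needs neither hyperbolicity nor a sign for the curvature.

\begin{thm}\label{marking}
Let $M$ be orientable, with convex boundary and no conjugate points, and let $M_1$ have the same lens data. Then $\partial M_1$ is convex, and every geodesic segment of $M_1$ minimizes length in its homotopy class. Moreover the boundary isometry extends to a diffeomorphism $M\to M_1$ under which corresponding geodesics are homotopic with fixed endpoints.
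\end{thm}

One would like to know that every surface with convex boundary and no conjugate points is lens rigid. We do not prove this. In the orientable case Theorem \ref{marking} reduces it to the marked problem. For nonorientable $M$ we obtain Theorem \ref{nonpos} only against surfaces $M_1$ without conjugate points. Note also that Theorem \ref{anosov} makes an assumption on both surfaces.

\bigskip

In Section \ref{chords} we compare the two universal covers as seen from one boundary point. In Section \ref{mark} we show that the comparison does not depend on the point, which gives Theorem \ref{marking}. Theorem \ref{nonpos} is proved in Section \ref{nonpossec} with the average angle of Otal \cite{Ot1}, a method also used in \cite{CFF,CH,GM}. Theorem \ref{anosov} is reduced to \cite{EL} in Section \ref{anosovsec}. Section \ref{flatsec} treats the flat cylinder, starting as in \cite{CH} from a count of intersections.

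\section{Chords}\label{chords}

We identify $\partial M$ with $\partial M_1$. The universal covers are $X$ and $X_1$, with distances $d,d_1$ and deck groups $G,G_1$. A \emph{chord} is a geodesic segment that meets the boundary exactly at its endpoints, and does so transversally.

When the boundary is convex, shortest paths are geodesics, and a geodesic tangent to the boundary lies in it. So a geodesic between boundary points is either a chord or a \emph{boundary segment}, which may be a single point.

Orient each boundary circle. Together with the inward normal, this orients the surface near its boundary. For a path between boundary points, put $\varepsilon=1$ if these orientations agree along the path, and $\varepsilon=-1$ otherwise. Suppose a chord of length $\ell$ leaves at angle $\theta$ to the positive tangent, and arrives at angle $\alpha\in(0,\pi)$ at the point with arclength coordinate $s$. If $j''+Kj=0$ along it, with $j(0)=0$ and $j'(0)=1$, then
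\begin{equation}\label{sign}
\frac{\partial s}{\partial\theta}=\frac{\varepsilon\, j(\ell)}{\sin\alpha}.
\end{equation}
Thus the scattering data determine $\varepsilon j(\ell)$. When $j(\ell)\neq0$, its sign is $(-1)^{\rm index}$.

The next lemma is a variant of \cite[Lemma 2.2]{GM}.

\begin{lemma}\label{morse}
Let $a,b$ lie in the universal cover of a surface with convex boundary. Suppose that all geodesics from $a$ to $b$ are nondegenerate of even index, and that those in the boundary have index $0$. Then there is exactly one.
\end{lemma}

\begin{proof}
Approximate the path space by spaces of broken geodesics \cite[\S16]{Mi}. By convexity, the negative gradient flow of the energy keeps the vertices in the surface. A critical point with a vertex on the boundary is a boundary segment, hence a nondegenerate local minimum. So the usual Morse theory applies, and gives one even-dimensional cell for each geodesic. Since the path space is contractible, there is only one cell.
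\end{proof}

In particular, if $M$ has convex boundary and no conjugate points, then any two points of $X$ are joined by a unique geodesic.

\begin{lemma}\label{unique}
Under the hypotheses of Theorem \ref{marking}, $\kappa_1=\kappa$, the surface $M_1$ is oriented compatibly with $\partial M$, and any two points of $\partial X_1$ are joined by a unique geodesic.
\end{lemma}

\begin{proof}
Tangent vectors have $TT=0$ in $M$, while they have $TT>0$ at a strictly concave point. Hence $\kappa_1\geq0$. The limit of $2\theta/TT$ as $\theta\to0$ is the geodesic curvature, so $\kappa_1=\kappa$. The two surfaces therefore have the same boundary segments.

Consider a boundary segment of length $s>0$. In $M$ we have $j>0$ on $(0,s]$, so geodesics starting at a small angle to the segment have $TT>s$. They then have $TT>s$ in $M_1$, which forces $j_1\geq0$ on $[0,s]$ and so $j_1>0$ on $(0,s)$. Call a boundary point \emph{regular} if $\kappa>0$ there or $\kappa\equiv0$ nearby. Regular points are dense. A nontrivial boundary segment starting at a regular point can be prolonged backward. Applying the argument to the reversed longer segment shows that the original one is nondegenerate of index $0$ in $M_1$.

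Orient $\partial M$ as the boundary of $M$. By \eqref{sign}, every chord of $M_1$ is nondegenerate and has $(-1)^{\rm index}=\varepsilon_1$. Now $\varepsilon_1$ depends only on the homotopy class, and each class contains a shortest path, for which $\varepsilon_1=1$. So $\varepsilon_1\equiv1$, which gives the orientation, and all chords have even index.

Lemma \ref{morse} now gives uniqueness when one endpoint $x$ is regular. If $x$ is not regular, two geodesics from $x$ to $y$ would give two from a nearby regular point to $y$. Indeed chords persist by nondegeneracy, and if one of the two is a nontrivial boundary segment we move $x$ into it.
\end{proof}

Chords of $X_1$ are therefore minimizing. Trapped vectors have measure $0$ in $U^+\partial M$, because the Liouville volume is finite. So every geodesic entering $X_1$ from the boundary is a limit of chords, and is minimizing. It also follows that the union of the chords is dense in $X_1$.

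\bigskip

We recall the shape of a universal cover. Cutting the surface into a disc along disjoint arcs divides $X$ into compact \emph{tiles}, arranged in a tree. Adjacent tiles meet along a \emph{wall}, which is an arc between boundary points that separates $X$. Adding its ends makes $X$ a closed disc, whose boundary circle $\CC$ contains $\partial X$ as an open dense set. In the orientable case a nontrivial deck transformation fixes exactly two points of $\CC$. Both are ends, one attracting and one repelling. A maximal minimizing geodesic has two distinct endpoints in $\CC$. The same holds for $X_1$ and $\CC_1$.

Let $x\in\partial X$ and $x_1\in\partial X_1$ lie over the same point. Given $p\in\partial X$, project the geodesic from $x$ to $p$ to $M$, take the corresponding chord or boundary segment of $M_1$, and lift it starting at $x_1$. Call its endpoint $h_{x,x_1}(p)$. By Lemma \ref{unique} this defines a bijection
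$$h_{x,x_1}:\partial X\to\partial X_1$$
that commutes with the projections to $\partial M$. Geodesics from a boundary point do not cross, so their endpoints are ordered by the initial angle, and by length along boundary segments. Hence $h_{x,x_1}$ preserves cyclic order, and extends to an orientation preserving homeomorphism $\CC\to\CC_1$. For $f\in G$ and $g\in G_1$ we have
\begin{equation}\label{deck}
h_{fx,x_1}\circ f=h_{x,x_1},\qquad h_{x,gx_1}=g\circ h_{x,x_1}.
\end{equation}
Reversing a geodesic gives
\begin{equation}\label{reverse}
h_{x,x_1}(p)=p_1\iff h_{p,p_1}(x)=x_1 .
\end{equation}
The same construction applies to two oriented surfaces of Anosov type with the same scattering data, where Lemma \ref{morse} gives uniqueness directly.

Finally, suppose that both surfaces have convex boundary and no conjugate points. By \eqref{sign} they have the same $\varepsilon$. So they are both orientable or both not, and in the latter case their orientation covers have the same data. An isometry of these covers that extends the boundary identification commutes with the deck involutions, since it does so on the boundary. This reduces Theorem \ref{anosov}, and the nonorientable version of Theorem \ref{nonpos} mentioned in the introduction, to the orientable case.

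\section{Recovering the marking}\label{mark}

Our goal is to show that all the maps $h_{x,x_1}$ agree up to deck transformations. We first show that they do so piecewise.

Call a symmetric function $\lambda\geq0$ on $X\times X$ a \emph{gauge} if $\lambda(a,b)\to\infty$ as $d(a,b)\to\infty$, and
$$\lambda(a,b)=\lambda(a,o)+\lambda(o,b)+O_R(1)$$
whenever $o$ is within $R$ of a shortest path from $a$ to $b$. The distance is a gauge. A second example appears in Section \ref{anosovsec}.

\begin{lemma}\label{coarse}
Let $x,p,q\in\partial X$ be distinct, and let $I$ be the set of boundary points on the closed arc from $p$ to $q$ that misses $x$. Then
$$\lambda(p,q)=\lambda(x,p)+\lambda(x,q)-2\inf_{r\in I}\lambda(x,r)+O(1).$$
\end{lemma}

\begin{proof}
Choose tiles containing $x,p,q$ and let $P$ be their median in the tree. Every path between two of the three points meets $P$.

The tile $P$ contains a point $o\in I$. This is clear if $p\in P$. Otherwise a wall of $P$ cuts $p$ off from $x$ and $q$, and one endpoint of that wall is in $I$. Similarly, if $x\notin P$, a wall of $P$ cuts $x$ off from all of $I$. So every path from $x$ to $I$ meets $P$.

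It follows that $\lambda(x,p)+\lambda(x,q)-\lambda(p,q)=2\lambda(x,o)+O(1)$, and that $\lambda(x,r)\geq\lambda(x,o)-O(1)$ for all $r\in I$.
\end{proof}

Assume that $\lambda$ and $\lambda_1$ are gauges with
\begin{equation}\label{gauge}
\lambda_1(x_1,h_{x,x_1}(p))=\lambda(x,p)\quad\text{for all }x,x_1,p.
\end{equation}
Equality of the lens data gives this for $d$ and $d_1$. By Lemma \ref{coarse}, each $h_{x,x_1}$ then preserves the gauge between \emph{any} two boundary points, up to a uniform constant.

Fix $x\neq y$ in $\partial X$ and a point $x_1$ as above. Put $h=h_{x,x_1}$, $y_1=h(y)$ and $h'=h_{y,y_1}$. For $p\in\partial X$ there is a unique $g(p)\in G_1$ with $h(p)=g(p)h'(p)$. Put $w(p)=g(p)y_1$. By \eqref{deck} and \eqref{reverse} we have $g(x)=g(y)=1$ and
\begin{equation}\label{fromp}
h_{p,h(p)}(x)=x_1,\qquad h_{p,h(p)}(y)=w(p).
\end{equation}

\begin{lemma}\label{breaks}
There is a finite set of ends of $X$ such that $g$ is constant on each complementary arc of $\CC$. If $g$ changes from $g_-$ to $g_+$ at $\zeta$, then $g_+g_-^{-1}$ fixes $h(\zeta)$.
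\end{lemma}

\begin{proof}
By \eqref{fromp}, $\lambda_1(x_1,w(p))\leq\lambda(x,y)+O(1)$. So $g$ takes finitely many values. For these values the closed sets $\{h=gh'\}$ cover $\CC$. If the sets for $g_-$ and $g_+$ meet at $\zeta$, then $g_+g_-^{-1}$ fixes $h(\zeta)$. Hence two distinct sets meet in at most two points, which are ends.
\end{proof}

We call an end at which $g$ changes a \emph{break}.

\begin{lemma}\label{glue}
Suppose there are no breaks, for any $y$. Then $h=h_{y,h(y)}$ for all $y$, and $h$ is the boundary map of a lift of a diffeomorphism $M\to M_1$ that is the identity on $\partial M$.
\end{lemma}

\begin{proof}
The first claim holds because $g\equiv1$. For $f\in G$ define $\rho(f)\in G_1$ by $h(fx)=\rho(f)x_1$. Then \eqref{deck} gives
$$h\circ f=h_{fx,h(fx)}\circ f=\rho(f)\circ h.$$
Since $h$ is a bijection over $\partial M$, $\rho$ is an isomorphism. As $X_1$ is contractible, $h$ extends to a $\rho$-equivariant map $X\to X_1$. This descends to a homotopy equivalence that is the identity on the boundary. By the Dehn--Nielsen--Baer theorem, such a map is homotopic relative to the boundary to a diffeomorphism.
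\end{proof}

We will use one more property of gauges. Let $\xi$ be the repelling fixed point of $k\in G_1$, and let $w\in\partial X_1$. For $n$ large, and then for $p$ close enough to $\xi$,
\begin{equation}\label{translate}
\lambda_1(w,p)-\lambda_1(k^{-n}w,p)=\lambda_1(w,k^{-n}w)+O(1),
\end{equation}
with an error independent of $n$. To see this, take a wall $W$ separating the fixed points of $k$. Every path from $w$ to $p$ crosses $k^{-n}W$, which is at bounded distance from $k^{-n}w$.

\bigskip

For the rest of this section we assume the hypotheses of Theorem \ref{marking}. Let $\mu$ be the Liouville measure on the oriented maximal geodesics through the interior of $X$. On those crossing a curve at angle $\theta$ it is $|\sin\theta|\,d\theta\,dt$. Since geodesics meet at most once, Crofton's formula reads
\begin{equation}\label{crofton}
4d(a,b)=\mu\{\text{geodesics whose endpoints separate $a$ from $b$}\}
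\end{equation}
for $a,b\in\partial X$. Combining four instances of this as in \cite{Ot1}, we get for $a,b,c,e\in\partial X$ in cyclic order
\begin{equation}\label{box}
\mu\{\text{geodesics from $(a,b)$ to $(c,e)$}\}=d(a,c)+d(b,e)-d(b,c)-d(a,e).
\end{equation}

\begin{lemma}\label{null}
The geodesics of $X$ ending at a given end $\zeta$ have measure $0$. Consequently $p\mapsto d(y,p)-d(x,p)$ extends continuously to $\CC$.
\end{lemma}

\begin{proof}
It suffices to treat the geodesics ending at $\zeta$ that cross a given compact geodesic segment. Let $m$ be their measure, and follow each of them for time $T\geq1$ after the crossing. The tangent vectors fill a set $A\subset UX$ of volume $mT$. These rays are minimizing and cross the same walls on the way to $\zeta$, so they stay a bounded distance from one another. Hence $A$ lies over a region of area at most $CT$.

Let $A_z$ be the fiber of $A$ over $z$, and $|A_z|$ its angular measure. The pairs of our geodesics that meet during this time have $\mu\times\mu$ measure
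$$\int_X\int_{A_z}\int_{A_z}|\sin(\theta-\theta')|\,d\theta\,d\theta'\,dz\ \geq\ c\int_X|A_z|^3\,dz\ \geq\ c\,\frac{(mT)^3}{(CT)^2},$$
by H\"older's inequality. The left side is at most $m^2$, because a pair meets at most once. Letting $T\to\infty$ gives $m=0$. The second claim now follows from \eqref{box}.
\end{proof}

We do not yet know the analogue of Lemma \ref{null} for $X_1$. What replaces it is that the jumps there have a sign.

\begin{prop}\label{nobreak}
There are no breaks.
\end{prop}

\begin{proof}
If $a,b,c,e\in\partial X_1$ are in cyclic order, then shortest paths from $a$ to $c$ and from $b$ to $e$ meet. Therefore
\begin{equation}\label{monge}
d_1(a,c)+d_1(b,e)\geq d_1(b,c)+d_1(a,e).
\end{equation}
Put $\beta_p=d_1(\cdot,p)-d_1(x_1,p)$. By \eqref{monge}, for $w\in\partial X_1$ the value $\beta_p(w)$ is monotone in $p$ near any end $\xi$. So it has limits $\beta^-(w)$ and $\beta^+(w)$ as $p$ tends to $\xi$ from before and from after. Let $\Delta=\beta^--\beta^+$. Then $\Delta(x_1)=0$, and \eqref{monge} shows that $\Delta(w)$ is nonincreasing as $w$ runs positively from $\xi$ around to $\xi$.

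Suppose that $k\neq1$ fixes $\xi$, and let $\eta$ be its other fixed point. Since $k$ preserves each side of $\xi$, the differences $\beta^\pm(kw)-\beta^\pm(w)$ do not depend on $w$. By \eqref{translate} they equal the same number $\tau\neq0$, and $\tau>0$ exactly when $\xi$ is repelling. Thus $\Delta$ is $k$-invariant. Being monotone, it is constant on each of the two arcs between $\xi$ and $\eta$.

Now let $\zeta$ be a break on the positive arc from $x$ to $y$. Put $\xi=h(\zeta)$, $k=g_+g_-^{-1}$ and $w=g_-y_1$, so that $w(p)$ changes from $w$ to $kw$ at $\zeta$. By \eqref{fromp},
$$d(y,p)-d(x,p)=\beta_{h(p)}(w(p)).$$
The left side is continuous at $\zeta$ by Lemma \ref{null}. Hence $\beta^-(w)=\beta^+(kw)$, which says that $\Delta(w)=\tau$.

Since $h_{p,h(p)}$ preserves cyclic order, \eqref{fromp} also shows that $x_1,\xi,w$ are positively ordered. So $\tau=\Delta(w)\geq\Delta(x_1)=0$, and $\xi$ is repelling. As $\Delta(w)\neq\Delta(x_1)$, the point $\eta$ lies between $w$ and $x_1$. The map $k$ moves $w$ toward $\eta$, so the cyclic order is
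$$x_1,\ \xi,\ w,\ kw,\ \eta .$$

Order $\CC_1\setminus\{x_1\}$ linearly. We have shown that, as $p$ runs from $x$ to $y$, the point $w(p)$ strictly increases at every break. But it starts and finishes at $y_1$. So this arc has no breaks. Reversing the orientations treats the other arc.
\end{proof}

By Lemma \ref{glue} we now have a single equivariant map $h$, with
\begin{equation}\label{isom}
d_1(h(p),h(q))=d(p,q)\quad\text{for all }p,q\in\partial X.
\end{equation}
The following lemma completes the proof of Theorem \ref{marking}.

\begin{lemma}\label{allmin}
Every geodesic of $X_1$ is minimizing.
\end{lemma}

\begin{proof}
Boundary segments are covered by Lemma \ref{unique}. Fix an interior point $z$. A geodesic from $p\in\partial X_1$ to $z$ keeps minimizing past $z$, so it is unique. Let $v(p)$ be the unit vector at $z$ pointing back along it. The map $v$ is continuous and preserves cyclic order, and each $v(p)$ is tangent to a minimizing maximal geodesic. It suffices to show that the one-sided limits $v^\pm$ of $v$ agree at every end $\xi$, since then $v$ has dense image.

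Let $b^\pm$ be subsequential limits of $\beta_p$ on all of $X_1$, as $p\to\xi$ from the two sides. They agree on $\partial X_1$, by \eqref{isom} and Lemma \ref{null}. If $p$ and $p'$ are on the same side of a chord, the argument for \eqref{monge} shows that $\beta_p-\beta_{p'}$ is monotone along that chord. So $b^--b^+$ is monotone along every chord and vanishes at its endpoints. The union of the chords is dense, so $b^-=b^+=:b$.

Let $\gamma^\pm$ be the geodesics through $z$ tangent to $v^\pm$. Passing to the limit gives $b(\gamma^\pm(t))=b(z)-t$ for small $t$ of either sign. Since $b$ is $1$-Lipschitz, $d_1(\gamma^-(-t),\gamma^+(t))\geq2t$ for small $t>0$. This forces $v^-=v^+$.
\end{proof}

\section{Nonpositive curvature}\label{nonpossec}

Here we prove Theorem \ref{nonpos}. Let $M$ have $K\leq0$ and let $M_1$ have the same lens data. Identify $\CC$ with $\CC_1$ by $h$. By Lemma \ref{allmin}, formula \eqref{box} holds in $X_1$ as well. So by \eqref{isom} the two Liouville measures induce the same measure on pairs of endpoints. This includes the trapped geodesics, and we will not need to know that they have measure $0$.

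For almost every $v\in UX_1$, then, there is a geodesic $\sigma_v$ through the interior of $X$ with the same endpoints as $\gamma_v$. Any two choices bound a flat strip. Let $R_\theta$ denote rotation by $\theta\in(0,\pi)$. By Lemma \ref{null}, for almost every $(v,\theta)$ the geodesics $\gamma_v$ and $\gamma_{R_\theta v}$ have four distinct endpoints. These are linked, so $\sigma_{R_\theta v}$ crosses $\sigma_v$ at an angle $\bar\theta(v,\theta)\in(0,\pi)$. A geodesic meets both sides of a flat strip at the same angle, so $\bar\theta$ does not depend on the choices. It descends to $UM_1\times(0,\pi)$.

The positively crossing pairs of geodesics of $X$, taken modulo $G$ with the measure $\mu\times\mu$, form the space $UM\times(0,\pi)$ with the measure $\sin\theta\,d\theta\,dv$. The same is true for $X_1$, and both induce the same measure on linked quadruples of endpoints modulo $G$. Hence for bounded continuous $F$,
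\begin{equation}\label{law}
\int_{UM_1}\int_0^\pi F(\bar\theta(v,\theta))\sin\theta\,d\theta\,dv={\rm Vol}(UM)\int_0^\pi F(\theta)\sin\theta\,d\theta .
\end{equation}
Taking $F=1$ shows that the two volumes agree.

\begin{lemma}\label{angles}
We have $\bar\theta(v,\theta)=\theta$ almost everywhere.
\end{lemma}

\begin{proof}
Following Otal, put $D(\theta)=\int_{UM_1}(\bar\theta(v,\theta)-\theta)\,dv$. Rotations preserve $dv$, and $\bar\theta(v,\theta)+\bar\theta(R_\theta v,\pi-\theta)=\pi$. So $D(\pi-\theta)=-D(\theta)$.

Let $a,b,c>0$ with $a+b+c=\pi$. The geodesics $\sigma_v$, $\sigma_{R_av}$, $\sigma_{R_{a+b}v}$ are concurrent or bound a triangle. The angles are $\bar\theta(v,a)$, $\bar\theta(R_av,b)$ and $\bar\theta(R_{a+b}v,c)$, and by Gauss--Bonnet their sum is at most $\pi$. Thus
$$D(a)+D(b)+D(c)\leq0$$
for almost every triple. Integrating against $\sin a\sin b\sin c\,da\,db$ gives $\int_0^\pi D\omega\leq0$, where
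$$\omega(a)=\sin a\int_0^{\pi-a}\sin b\,\sin(a+b)\,db=\tfrac12\sin a\,\big((\pi-a)\cos a+\sin a\big).$$
Now $\omega(a)-\omega(\pi-a)=\frac\pi2\sin a\cos a$. By the symmetry of $D$ we conclude that
$$\int_0^\pi D(\theta)\cos\theta\sin\theta\,d\theta\leq0 .$$

By strict concavity, $\sin\theta+(\bar\theta-\theta)\cos\theta-\sin\bar\theta\geq0$, with equality only when $\bar\theta=\theta$. Integrate this against $\sin\theta\,d\theta\,dv$. The two sine terms cancel by \eqref{law}, and what remains is the nonpositive integral above. So equality holds almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonpos}]
By continuity, any two crossing chords of $X_1$ meet at the same angle as the corresponding chords of $X$. Fix corresponding chords $\gamma$ and $\gamma_1$ of length $\ell$. Let $u,j$ solve the Jacobi equation along $\gamma$ with initial data $(1,0)$ and $(0,1)$, and define $u_1,j_1$ likewise.

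Fix $t\in(0,\ell)$ and rotate $\gamma_1$ about $\gamma_1(t)$. This variation has Jacobi field $u_1(t)j_1-j_1(t)u_1$. Because $\kappa=\kappa_1$, the corresponding variation of $\gamma$ has the same initial data, so its field is $J=u_1(t)j-j_1(t)u$. Angles are preserved, so at some $\bar t\in(0,\ell]$ we have $J(\bar t)=0$ and $J'(\bar t)=1$. This means that
$$u(\bar t)=u_1(t),\qquad j(\bar t)=j_1(t).$$
Since $(u/j)'=-j^{-2}$ and $(u_1/j_1)'=-j_1^{-2}$, we get $d\bar t/dt=1$. Also $\bar t\to0$ as $t\to0$. Hence $j=j_1$ along every chord and, by density, along every geodesic entering from the boundary.

Polar coordinates at $x$ and at $x_1$ parametrize the interiors of $X$ and $X_1$ by the same set $\{0<\theta<\pi,\ 0<t<TT(x,\theta)\}$. In both cases the metric is $dt^2+j^2d\theta^2$. The resulting isometry extends to the completions, and equals $h$ on $\partial X$. It is equivariant because $h$ is, so it descends to the required isometry $M\to M_1$.
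\end{proof}

\section{Anosov type}\label{anosovsec}

We turn to Theorem \ref{anosov}. By Section \ref{chords} we may assume that both surfaces are oriented. We use three known results about an oriented surface of Anosov type.
\begin{enumerate}
\item Its trapped geodesics have Liouville measure $0$ \cite[\S2.4]{Gu}.
\item It embeds isometrically in a closed surface with Anosov geodesic flow \cite{CEG}.
\item Two metrics of Anosov type on it whose lifts have the same distance function on $\partial X\times\partial X$ differ by a diffeomorphism fixing the boundary \cite[Theorem 1.1]{EL}.
\end{enumerate}

For $a,b\in X$ let $J(a,b)=j(d(a,b))$, computed along the geodesic from $a$ to $b$. This is symmetric in $a$ and $b$. By \eqref{sign}, its values on the boundary are part of the scattering data. It will take the place of the travel time.

\begin{lemma}\label{jac}
The function $\lambda=\log(1+J)$ is a gauge. For every end $\zeta$ and all $a,b\in X$, the limit
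$$B_\zeta(a,b)=\lim_{p\to\zeta}\big(\log J(a,p)-\log J(b,p)\big)$$
exists.
\end{lemma}

\begin{proof}
By (2), $X$ is a convex subset of the universal cover of a closed Anosov surface. There the unstable bundle gives a H\"older solution $r$ of the Riccati equation. Along any geodesic, $E(t)=\int_0^tr$ is at least $ct-C$ for uniform constants $c,C>0$. Reduction of order gives
$$j(t)=e^{E(t)}\int_0^te^{-2E(s)}\,ds .$$
The last integral is bounded above, and is bounded below for $t\geq1$. So $\lambda(a,b)$ differs by $O(1)$ from the integral of $r$ from $a$ to $b$.

For an Anosov geodesic flow, two segments in the cover whose endpoints are a bounded distance apart are exponentially close away from their endpoints. As $r$ is H\"older, its integrals over them differ by $O(1)$. Hence $\lambda$ is a gauge.

As $p\to\zeta$, the segments from $a$ and from $b$ to $p$ converge to asymptotic rays, and they approach each other at a uniform exponential rate. So the difference of the two integrals of $r$ converges. The factors $\int e^{-2E}$ converge as well.
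\end{proof}

\begin{proof}[Proof of Theorem \ref{anosov}]
The gauges $\log(1+J)$ and $\log(1+J_1)$ satisfy \eqref{gauge}, so Lemma \ref{breaks} applies. Suppose that $\zeta$ is a break, and put $\xi=h(\zeta)$, $k=g_+g_-^{-1}$ and $w=g_-y_1$. By \eqref{fromp},
$$\frac{J(y,p)}{J(x,p)}=\frac{J_1(w(p),h(p))}{J_1(x_1,h(p))}.$$
Letting $p\to\zeta$ from both sides gives $B_\xi(w,x_1)=B_\xi(kw,x_1)$, that is, $B_\xi(w,kw)=0$. Since $k$ fixes $\xi$, it follows that $B_\xi(w,k^nw)=0$ for all $n\in\Z$. This contradicts \eqref{translate}.

So there are no breaks, and Lemma \ref{glue} applies. The map $h$ takes the endpoints of each chord to those of a chord with the same initial vector. It therefore preserves the Liouville measure on chords. By (1), chords have full measure in both covers, so \eqref{crofton} gives $d_1(h(p),h(q))=d(p,q)$. Pull back the metric of $M_1$ by the diffeomorphism of Lemma \ref{glue} and apply (3).
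\end{proof}

\section{The flat case}\label{flatsec}

It remains to prove Theorem \ref{flat}. After scaling, $M=[0,1]\times\R/L\Z$. Let $M_1$ have the same scattering data. Then every geodesic entering $M_1$ transversally leaves through the other boundary circle.

\begin{lemma}
The boundary of $M_1$ is geodesic.
\end{lemma}

\begin{proof}
Near a strictly convex point there are short chords that return to the same circle, so there is no such point.

Suppose that some boundary arc is strictly concave. Its tangent vectors have $TT>0$ and $S(v)=v$, so they generate closed geodesics. Along the arc $TT$ is finite and lower semicontinuous, hence continuous at some $v$. Extend $M_1$ slightly and consider the return map of $\gamma_v$ on a small transversal to the flow at $v$.

The geodesics tangent to the arc form a curve in the transversal. It separates those that hit the arc from those that miss it. The return map fixes this curve pointwise and preserves the symplectic form, so it preserves each side. Hence a geodesic leaving the arc at a small angle returns to the arc, a contradiction.
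\end{proof}

Let $B_0\subset\partial X_1$ be a lift of the bottom circle, with arclength coordinate $x$. Let $\gamma_{x,\theta}$ be the chord starting at $x$ with angle $\theta\in(0,\pi)$. By continuity all these chords end on one lift $B_1$ of the top circle, at the point with coordinate $x+\cot\theta$. A shortest path from $B_0$ to any point over the top circle is one of them. So $B_1$ is the only lift of the top circle, $M_1$ is a cylinder, and each $\gamma_{x,\theta}$ is the unique shortest path between its endpoints. By the first variation formula its length is
$$\frac1{\sin\theta}+c$$
for a constant $c$. The difficulty is to show that $c=0$.

By \eqref{sign}, these chords have no conjugate points and have the same $\varepsilon$ as in $M$. So the Jacobi field $\partial_x\gamma_{x,\theta}$ has normal component of the same sign at both ends, and hence nowhere zero. Two of the chords cross exactly when their endpoints interlace. Thus for each $\theta$ they form a smooth foliation of $M_1$.

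Let $V_\theta$ be the unit tangent field of this foliation, and let $\varphi(z,\theta)$ be the angle from $V_{\pi/2}(z)$ to $V_\theta(z)$. Put $\nu=\partial_\theta\varphi$. Invariance of the Liouville measure gives
\begin{equation}\label{nu}
\nu\,dA=\sin\theta\,dx\,dt,
\end{equation}
where $t$ is arclength along $\gamma_{x,\theta}$. In particular $\nu>0$ and
\begin{equation}\label{first}
\int_{M_1}\nu\,dA=L(1+c\sin\theta).
\end{equation}

\begin{lemma}\label{identity}
For every $\theta\in(0,\pi)$,
$$\int_{M_1}\big(\nu(\nu^2-1)^2+5\nu\nu_\theta^2\big)\,dA=Lc\sin\theta .$$
\end{lemma}

\begin{proof}
Let $x_\theta(z)$ be the starting point of the leaf of $V_\theta$ through $z$. By \eqref{nu}, $|\nabla x_\theta|=\nu/\sin\theta$. For $\theta_1<\theta_2$, the map $(x_{\theta_1},x_{\theta_2})$ takes $X_1$ bijectively onto the strip $0\leq x_2-x_1\leq\cot\theta_1-\cot\theta_2$. Computing the area of one period of the strip in two ways gives
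\begin{equation}\label{count}
\int_{M_1}\nu(\theta_1)\nu(\theta_2)\sin\big(\varphi(\theta_2)-\varphi(\theta_1)\big)\,dA=L\sin(\theta_2-\theta_1).
\end{equation}
Take $\theta_1=\theta-\delta$ and $\theta_2=\theta+\delta$, and compare the coefficients of $\delta$ and $\delta^3$:
$$\int\nu^3=L,\qquad\int\Big(\tfrac73\nu^2\nu_{\theta\theta}-2\nu\nu_\theta^2-\tfrac43\nu^5\Big)=-\tfrac43L .$$
Differentiating the first identity twice gives $\int\nu^2\nu_{\theta\theta}=-2\int\nu\nu_\theta^2$. The second then becomes $\int(\nu^5+5\nu\nu_\theta^2)=L$. Subtract $2\int\nu^3=2L$ and add \eqref{first}.
\end{proof}

By Lemma \ref{identity}, $\|\partial_\theta\nu^{3/2}\|_{L^2}=O(\theta^{1/2})$. So as $\theta\to0$, the function $\nu^{3/2}$ is within $O(\theta^{3/2})$ in $L^2$ of a limit. Let $Z$ be the zero set of that limit. Then $\int_Z\nu^3=O(\theta^3)$, and H\"older's inequality gives
\begin{equation}\label{bounded}
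\int_Z\nu\,dA=O(\theta).
\end{equation}
By \eqref{nu}, this says that the average time a leaf spends in $Z$ stays bounded.

As $\theta\to0$ the fields $V_\theta$ turn monotonically to a limit $V$. They are uniformly Lipschitz on compact subsets of the interior, because their leaves are disjoint geodesics. So the convergence is locally uniform there, and the leaves of $V$ are geodesics that minimize in $X_1$. These never reach the boundary, since they would do so transversally while the leaves of $V_\theta$ do so at angle $\theta$.

\begin{lemma}\label{closed}
Every leaf of $V$ closes up after one turn around $M_1$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the interior of one leaf of $V_{\pi/2}$, parametrized by $t$. The field $V$ is transverse to $V_{\pi/2}$, and its leaves lift to minimizing lines in the strip $X_1$. So $V$ has a first return map $P$, which is an increasing homeomorphism of $\Sigma$. It is the locally uniform limit of the return maps $P_\theta$ of the $V_\theta$. These satisfy $P_\theta(t)>t$ where they are defined, so $P(t)\geq t$.

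Suppose that $P(t_0)>t_0$. Let $I$ be the largest open interval about $t_0$ on which $P(t)>t$, and let $B\subset M_1$ be the open set swept out by the leaves of $V$ through $I$.

On a compact subinterval of $I$, $P_\theta(t)-t$ has a positive lower bound for small $\theta$. So each leaf of $V_\theta$ meets that subinterval a bounded number of times. It therefore spends a bounded time in any compact $U\subset B$. By \eqref{nu}, $\int_U\nu\to0$. Hence $B\subset Z$ up to a null set.

On the other hand, every leaf of $V_\theta$ meets $[t_0,P_\theta(t_0)]$. Given $N$, if $\theta$ is small enough it then follows a leaf of $V$ inside $B$ for time at least $N$. So $\int_B\nu\,dA\geq NL\sin\theta$, which contradicts \eqref{bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
By symmetry, Lemma \ref{closed} also holds for the limit $V'$ of $V_\theta$ as $\theta\to\pi$. The lifted leaves of $V$ and $V'$ through an interior point are minimizing and invariant under the deck group. They meet infinitely often, so they coincide, and $V'=-V$. Thus $\varphi(z,\cdot)$ sweeps out an interval of length $\pi$.

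Write \eqref{count} with the absolute values of the sines, so that it holds for all $\theta_1,\theta_2$, and integrate over $\theta_2\in(0,\pi)$. This gives $2\int\nu\,dA=2L$. By \eqref{first}, $c=0$, and then Lemma \ref{identity} gives $\nu\equiv1$. At $\theta=\pi/2$, equation \eqref{nu} now says that the metric of $M_1$ is $dt^2+dx^2$ on $[0,1]\times\R/L\Z$, in coordinates that extend the identification of the boundaries.
\end{proof}

\end{document}
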